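\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newcommand{\RR}{\mathbb R}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Proof}[1]{\noindent{\bf Proof of #1:} }
\newcommand{\ProofEnd}{\hfill$\square$\medbreak}

\title{\bf Harmonic Functions on Manifolds with\\ Nonnegative Ricci Curvature\\ and Subquadratic Volume Growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\bf We show that a complete noncompact manifold with nonnegative Ricci curvature and volume growth $o(R^2)$ carries a nonconstant harmonic function of polynomial growth only if it is the product of a line and a compact manifold. The volume hypothesis is optimal. For linear volume growth, we also find the optimal growth condition on the function.}

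\bigskip

Let $M^n$, $n\ge2$, be complete, connected and noncompact, with nonnegative Ricci curvature. It has been known since the 1970s that harmonic functions of sublinear growth on $M$ are constant [ChgYau], and that the volume of $M$ grows at least linearly [Yau]. Sormani [So3] proved that if the volume growth is linear, then a nonconstant harmonic function of polynomial growth forces $M$ to split. Her theorem has two growth hypotheses, one on the volume and one on the function. We determine how far each can be relaxed.

Call $M$ a {\em cylinder} if it is isometric to $N\times\RR$ with $N$ compact. Fix $p\in M$ and, for a harmonic function $f$, put
\[
v(R)=\frac{\Vol B_p(R)}{\Vol B_p(1)},\qquad \omega(R)=\osc_{B_p(R)}f .
\]

\begin{theorem}\label{main}
If $\Vol B_p(R)=o(R^2)$ and $M$ has a nonconstant harmonic function of polynomial growth, then $M$ is a cylinder. More generally, if $M$ is not a cylinder, then, whatever its volume growth, every harmonic function satisfies
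\begin{equation}\label{growth}
\omega(R)\ \ge\ \frac{\omega(1)}{e}\,\exp\Big(c_n\int_1^R\frac{ds}{\sqrt{v(s)}}\Big)\qquad\text{for all }R\ge1,
\end{equation}
where $c_n>0$ depends only on $n$.
\end{theorem}

By (\ref{growth}), the first statement also holds if $v(R_i)=o(R_i^2/\log^2R_i)$ along a single sequence $R_i\to\infty$. It fails for quadratic volume growth in every dimension (Example \ref{ex1}).

\begin{theorem}\label{rate}
Suppose that $M$ is not a cylinder and $v(R)=O(R^\alpha)$ with $1\le\alpha<2$. Then every nonconstant harmonic function satisfies
\[
\liminf_{R\to\infty}\frac{\log\log\omega(R)}{\log R}\ \ge\ 1-\min\Big\{\frac\alpha2,\ C_n\sqrt{\alpha-1}\Big\}.
\]
If the volume growth is linear, then
\begin{equation}\label{linear}
\omega(R)\ \ge\ \exp\big(R\,e^{-o(\sqrt{\log R})}\big).
\end{equation}
\end{theorem}

Thus ``polynomial growth'' in Sormani's theorem may be replaced by growth $\exp(R^{1-\epsilon})$, for any $\epsilon>0$. Example \ref{ex2} shows that (\ref{linear}) is optimal for $n\ge4$. It also shows that $\sqrt{\alpha-1}$ is the right order as $\alpha\to1$, and that $\alpha/2$ is right to first order as $\alpha\to2$. We do not determine the exact exponent for $1<\alpha<2$.

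Both theorems come from estimates on the size of $M$ at infinity. Let $D(R)$ be the diameter of $\partial B_p(R)$, measured in $M$.

\begin{theorem}\label{geom}
\begin{itemize}
\item[(a)] If $R_i\to\infty$ and $(M,R_i^{-1}d,p)$ converges to a space of rectifiable dimension $k$, then $\liminf v(R_i)/R_i^k>0$.
\item[(b)] If $M$ is not a cylinder and $v(R)=o(R^2)$, then $D(R)\le C_n\sqrt{v(R)}$ for all large $R$. In particular $D(R)=o(R)$.
\item[(c)] Under the hypotheses of Theorem \ref{rate}, $D(R)\le R^{C_n\sqrt{\alpha-1}+o(1)}$. If the volume growth is linear, then $D(R)\le e^{o(\sqrt{\log R})}$.
\end{itemize}
\end{theorem}

The passage from small spheres to rapid growth of harmonic functions is due to Kasue [Kas], Sormani [So3] and Carron [Car]. What is new here is the bound on the spheres. For linear volume growth, Sormani proved $D(R)=o(R)$ on manifolds other than cylinders [So2].

The closest work beyond linear volume growth is that of Ye. In [Ye1] he treats harmonic functions of {\em linear} growth when $\liminf\log v(R)/\log R<2$. In [Ye2] he obtains the first conclusion of Theorem \ref{main} under additional hypotheses. One version assumes a unique asymptotic cone, which must be a metric cone unless this lower limit is $1$. Another, building on Shen and Wei [ShWei], assumes a lower bound on the volumes of unit balls. Part (a) of Theorem \ref{geom} proves the conjecture stated in [Ye2] for rectifiable dimension, without its noncollapsing hypothesis. Part (b) answers the question of Navarro, Pan and Zhu [NPZ2] on whether subquadratic relative volume growth implies sublinear diameter growth. Together with [So4], it also shows that $\pi_1(M)$ is finitely generated when $v(R)=o(R^2)$, which answers a question from [NPZ1].

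Our main estimate, Proposition \ref{key}, counts balls of radius $\sqrt R$ at distance $R$ from $p$. It plays the log-Harnack inequality against a weighted $L^2$ bound for the heat kernel. Heat kernel entropy was recently used to bound volume from above by Ge [Ge]. For background on the analysis see [SchYau].

\section{Background}

Constants $C,c>0$ depend only on $n$ and on any subscripts shown. Write $V(x,s)=\Vol B_x(s)$ and $r=d(p,\cdot)$. We use volume doubling freely. The Bishop--Gromov and Calabi--Yau inequalities also give
\begin{equation}\label{vol}
\Vol\{|r-R|<w\}\le \frac{Cw}{R}V(p,R)\quad(w\le R/2),\qquad
\frac{V(x,s)}{s}\le C\frac{V(x,s')}{s'}\quad(s\le s').
\end{equation}

Fix a ray $\gamma$ from $p$, with Busemann function $b(x)=\lim_{t\to\infty}(t-d(x,\gamma(t)))$. Then $b\le r$, $b(\gamma(t))=t$, and $|\nabla b|=1$ almost everywhere. As distributions, $\Delta b\ge0$ and $\Delta r^2\le2n$.

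Let $P_t=e^{t\Delta}$, with kernel $H(x,y,t)$. The operator $P_t$ does not increase Lipschitz constants, $P_tb$ is nondecreasing in $t$, and $P_t(r^2)\le r^2+2nt$. By [LiYau],
\begin{equation}\label{LY}
\frac{c\,e^{-d(x,y)^2/3t}}{V(x,\sqrt t)}\le H(x,y,t)\le\frac{C\,e^{-d(x,y)^2/5t}}{V(x,\sqrt t)} .
\end{equation}
Hence the entropy $S(x,t)=-\int H(x,y,t)\log H(x,y,t)\,dy$ and its average $\bar S(x,t)=\int_0^1S(x,st)\,ds$ satisfy
\begin{equation}\label{ent}
|S(x,t)-\log V(x,\sqrt t)|+|\bar S(x,t)-\log V(x,\sqrt t)|\le C .
\end{equation}
The log-Harnack inequality [BGL, Wa] says that
\begin{equation}\label{harnack}
\int H(x,y,t)\log\frac{H(x,y,t)}{H(p,y,t)}\,dy\le\frac{r(x)^2}{4t}.
\end{equation}
Let $W$ be the quadratic Wasserstein distance and let $\mathcal S(\rho\,dy)=-\int\rho\log\rho$. For probability measures $\mu,\nu$ with finite second moment and finite entropy, the heat flow satisfies the evolution variational inequality [Er]
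\begin{equation}\label{evi}
\tfrac12W^2(P_t\mu,\nu)-\tfrac12W^2(\mu,\nu)\le t\,\big(\mathcal S(P_t\mu)-\mathcal S(\nu)\big).
\end{equation}

We need three facts about a pointed Gromov--Hausdorff limit $X$ of complete noncompact $n$-manifolds with nonnegative Ricci curvature.
\begin{itemize}
\item[(L1)] For a unique $k\ge1$, the {\em rectifiable dimension}, the points with unique tangent cone $\RR^k$ have full renormalized limit measure, and so are dense [CoNa]. If $k=1$, then $X$ is a line or a half-line [Ho].
\item[(L2)] Let $z_i$ converge to such a point and let $\delta>0$. There are arbitrarily small $s>0$ such that, for large $i$, there is a harmonic map $u:B_{z_i}(2s)\to\RR^k$ with $|\nabla u|\le C$ whose Gram matrix $(\langle\nabla u_a,\nabla u_b\rangle)$ has mean distance at most $\delta$ from the identity [ChCo1, ChNa].
\item[(L3)] If $X$ contains a line, then $X=\RR\times Z$ and its limit measure is a product $dt\otimes m_Z$ [ChCo1, ChCo2].
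\end{itemize}

The first lemma runs the heat flow at two different speeds, as in the space-time Wasserstein estimates of Kuwada [Ku].

\begin{lemma}\label{twotime}
For $x,x'\in M$ and $t,t'>0$,
\[
\tfrac12W^2(P_t\delta_x,P_{t'}\delta_{x'})-\tfrac12d(x,x')^2\le(t'-t)\big(\bar S(x',t')-\bar S(x,t)\big).
\]
\end{lemma}

\Proof{Lemma}
The function $F(s)=\frac12W^2(P_{st}\delta_x,P_{st'}\delta_{x'})$ is continuous on $[0,1]$. Apply (\ref{evi}) to each argument in turn. For $s>0$, this bounds the upper right derivative of $F$ by $(t'-t)(S(x',st')-S(x,st))$. Now integrate.
\ProofEnd

If $M$ is not a cylinder, then it has one end [ChGr]. In that case let $U_R$ be the unbounded component of $\{r>R\}$ and let $\Sigma_R=\partial U_R$. Then $M\setminus U_R$ is compact and $\gamma(R)\in\Sigma_R\subset\partial B_p(R)$. Versions of the next lemma are well known (see [Ye2]).

\begin{lemma}\label{conn}
If $M$ is not a cylinder, then $\Sigma_R$ is connected.
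\end{lemma}

\Proof{Lemma}
Suppose that $\Sigma_R$ is the union of nonempty compact sets $A,A'$ with $d(A,A')>3\delta>0$. Define a continuous map $F:M\to\RR/\mathbb Z$ by $F=\min\{1,d(\cdot,A)/\delta\}$ on $\bar U_R$ and $F=0$ elsewhere. A path from $A$ to $A'$ in $\bar U_R$, closed up by minimal geodesics through $p$, is a loop on which $F$ has degree one. So the covering space
\[
\{(x,t)\in M\times\RR:\ F(x)=t \bmod 1\}
\]
is connected. Since $F=0$ outside a compact set, the set $\{|t|=1/2\}$ is compact, and the tail of $\gamma$ has lifts with $t=-1,0,1$. The cover therefore has at least three ends, contrary to [ChGr].
\ProofEnd

The following is the iteration step of [So3], in the form we need.

\begin{lemma}\label{step}
There is $C_1=C_1(n)$ with the following property. If $M$ is not a cylinder and $\Sigma_R\subset\bar B_{\gamma(R)}(\delta)$, then $\omega(R+C_1\delta)\ge e\,\omega(R)$.
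\end{lemma}

\Proof{Lemma}
Use the maximum principle on $M\setminus U_R$, and then the gradient estimate [ChgYau] on $B_{\gamma(R)}(C_1\delta)$, with $C_1>2$. This gives
\[
\omega(R)\le\osc_{\Sigma_R}f\le2\delta\sup_{\bar B_{\gamma(R)}(\delta)}|\nabla f|\le \frac{C}{C_1}\,\omega(R+C_1\delta).
\]
Take $C_1$ large.
\ProofEnd

Finally we record, with proof, a familiar property of the maps in (L2). A set is {\em $\rho$-separated} if its points are at mutual distance at least $\rho$.

\begin{lemma}\label{count}
Let $u:B_x(2s)\to\RR^k$, $k\le n$, be harmonic with $|\nabla u|\le C$. Suppose that its Gram matrix $E$ has mean determinant at least $1/2$ on $B_x(s/2)$. There is $\epsilon_0(n)>0$ such that every measurable $G\subset B_x(s)$ with $\Vol(B_x(s)\setminus G)\le\epsilon_0V(x,s)$ contains a $\rho$-separated set of at least $c(s/\rho)^k$ points, for each $0<\rho\le s$.
\end{lemma}

\Proof{Lemma}
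Rescale so that $s=1$, and normalize the measure so that $V(x,1)=1$. Bochner's formula with a cutoff gives $\int_{B_x(1)}|\nabla^2u|^2\le C$.

Let $0\le\chi\le1$ be a $2$-Lipschitz function equal to $1$ on $B_x(1/2)$ and to $0$ outside $B_x(1)$. Let $(E^{ab})$ be the cofactor matrix of $E$, and put $Y_a=\chi\sum_bE^{ab}\nabla u_b$. Then
\[
\langle Y_a,\nabla u_b\rangle=\delta_{ab}\,\chi\det E,\qquad \int|\operatorname{div}Y_a|\le C .
\]
Let $\nu$ be the image under $u$ of the measure $\chi\det E\,dy$. For $\phi\in C^1_c(\RR^k)$,
\[
\Big|\int\partial_a\phi\,d\nu\Big|=\Big|\int\langle Y_a,\nabla(\phi\circ u)\rangle\Big|\le C\sup|\phi| .
\]
So $\nu$ has a density of bounded variation, and the Sobolev inequality gives $\nu(A)\le C|A|^{1/k}$ for Borel sets $A$.

If a maximal $\rho$-separated subset of $G$ has $N$ points, then $u(G)$ lies in a union $A$ of $N$ balls of radius $C\rho$. For small $\epsilon_0$ we have $\nu(A)\ge\int_G\chi\det E\ge c$. Hence $N\rho^k\ge c$.
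\ProofEnd

\section{Proof of Theorem \ref{main}}

In this section we also prove parts (a) and (b) of Theorem \ref{geom}. The main estimate requires no assumption on the volume growth or on the ends of $M$.

\begin{proposition}\label{key}
Let $\epsilon>0$ and $\sqrt R\le\ell\le R/10$. The ball $B=B_{\gamma(R)}(\ell)$ contains a measurable set $G$ with $\Vol(B\setminus G)\le\epsilon\Vol B$, such that every $\sqrt R$-separated subset of $G$ has at most
\[
C_\epsilon\,\frac{\ell}{R}\sqrt{v(R)}
\]
points.
\end{proposition}

\Proof{Proposition}
Note that $R\ge100$ and $\ell\ge10$.

\smallskip\noindent{\em Step 1: a weighted $L^2$ bound.} Put
\[
\kappa(s)=e^{-|s-R|/\ell},\qquad\theta(s)=\frac1{2\ell}\int_0^s\kappa,\qquad\psi=r-\theta(r).
\]
Then $0\le\theta\le1$, $0<\theta'\le1/2$ and $\psi\ge r/2$. Define
\[
\xi_t=\frac{\psi^2}{2(t+1)},\qquad \Phi_t=H(p,\cdot,t)^2e^{\xi_t}.
\]
Almost everywhere,
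\[
\partial_t\xi+\tfrac12|\nabla\xi|^2=-\frac{\psi^2\,(2\theta'-\theta'^2)}{2(t+1)^2}\le-\frac{\psi^2\,\theta'}{2(t+1)^2}.
\]
We use the integrated maximum principle [Gri]. For a solution $u$ of the heat equation, integration by parts gives
\[
\frac d{dt}\int u^2e^\xi\le\int u^2e^\xi\big(\partial_t\xi+\tfrac12|\nabla\xi|^2\big).
\]
Apply this to the Dirichlet heat kernels of an exhaustion and pass to the limit. For $T\ge1$ we obtain
\[
\int\Phi_T+\int_1^T\!\!\int\frac{\psi^2\theta'(r)}{2(t+1)^2}\,\Phi_t\,dy\,dt\ \le\ \int\Phi_1\ \le\ \frac C{V(p,1)} .
\]
The last inequality follows from (\ref{LY}), since $\xi_1\le r^2/4$ and $1/4<2/5$.

For $R\le t\le2R$ and $r\ge R/2$, the weight in the double integral is at least $c\kappa(r)/\ell$. For $r<R/2$ we have $\kappa(r)\le2\ell/R$. So there is a time $t\in[R,2R]$, fixed from now on, with
\begin{equation}\label{upper}
\int\kappa(r)\,\Phi_t\le\frac{C\ell}{R\,V(p,1)} .
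\end{equation}

\noindent{\em Step 2: the set $G$.} This step is an excess estimate of the kind used in [CoNa]. Let
\[
h=\frac{r^2+R^2}{2R}-b .
\]
Then $h\ge0$, $h(\gamma(R))=0$ and $P_sh\le h+ns/R$. In particular
\[
F=h-P_th+nt/R\ge0,
\]
and $a(s)=P_sh(\gamma(R))$ lies in $[0,ns/R]$.

Put $s_j=\ell^2+jt$ and $m=\lceil\ell^2/t\rceil$. The $m$ differences $a(s_j)-a(s_{j+1})$, $0\le j<m$, have sum at most $a(\ell^2)\le mnt/R$. So one of them is at most $nt/R$. For that index, $s_j\in[\ell^2,2\ell^2]$ and
\[
P_{s_j}F(\gamma(R))=a(s_j)-a(s_{j+1})+nt/R\le4n .
\]
By (\ref{LY}), the mean of $F$ over $B$ is at most a constant $C$. Let $G=\{x\in B:F(x)\le C/\epsilon\}$. Then $\Vol(B\setminus G)\le\epsilon\Vol B$.

Since $P_tb\ge b$, we have $r^2-P_t(r^2)\le2RF$. Also $\psi^2\ge r^2-2r$ everywhere, and $P_tr\le CR$ on $B$. Therefore
\begin{equation}\label{good}
P_t\xi_t(x)\ge\frac{r(x)^2}{2t}-C_\epsilon\qquad\text{for }x\in G.
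\end{equation}

\noindent{\em Step 3: counting.} Let $x\in G$. By (\ref{harnack}), (\ref{good}) and (\ref{ent}),
\[
P_t(\log\Phi_t)(x)\ \ge\ -2S(x,t)-\frac{r(x)^2}{2t}+P_t\xi_t(x)\ \ge\ -2\log V(x,\sqrt R)-C_\epsilon .
\]
Jensen's inequality now gives
\begin{equation}\label{lower}
P_t\Phi_t(x)\ge c_\epsilon\,V(x,\sqrt R)^{-2}.
\end{equation}

Let $x_1,\dots,x_N\in G$ be $\sqrt R$-separated and put $V_i=V(x_i,\sqrt R)$. For $j\ge1$, a ball of radius $j\sqrt R$ contains at most $Cj^n$ of these points. Moreover $d(x_i,y)\ge|r(y)-R|-\ell$ and $\ell\ge\sqrt R$. So by (\ref{LY}),
\[
\sum_iV_i\,H(x_i,y,t)\le C\sum_ie^{-d(x_i,y)^2/10R}\le Ce^{-\min_id(x_i,y)/\sqrt R}\le C\kappa(r(y)).
\]
Multiply (\ref{lower}) at $x_i$ by $V_i$, sum over $i$, and use (\ref{upper}). This yields
\[
\sum_i\frac1{V_i}\le\frac{C_\epsilon\,\ell}{R\,V(p,1)} .
\]
The balls $B_{x_i}(\sqrt R/2)$ are disjoint and lie in $\{|r-R|<2\ell\}$. So (\ref{vol}) gives $\sum_iV_i\le C\ell\,V(p,R)/R$. By the Cauchy--Schwarz inequality, $N^2\le C_\epsilon(\ell/R)^2v(R)$.
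\ProofEnd

\begin{corollary}\label{limit}
Let $(M_i,p_i,\gamma_i)$ be a sequence of $n$-manifolds as above, with volume ratios $v_i$. Suppose that $\ell_i\le R_i/10$, that $\ell_i/\sqrt{R_i}\to\infty$, and that $(M_i,\ell_i^{-1}d,\gamma_i(R_i))$ converges to a space of rectifiable dimension $k$. Then
\[
\Big(\frac{\ell_i}{\sqrt{R_i}}\Big)^k=O\Big(\frac{\ell_i}{R_i}\sqrt{v_i(R_i)}\Big).
\]
\end{corollary}

\Proof{Corollary}
By (L1) and (L2), there are a fixed $s>0$ and, for large $i$, balls $B_{z_i}(s\ell_i)\subset B_{\gamma_i(R_i)}(\ell_i)$ to which Lemma \ref{count} applies. Each fills at least a fraction $cs^n$ of the larger ball. Apply Proposition \ref{key} with $\epsilon=cs^n\epsilon_0$, and Lemma \ref{count} to $G\cap B_{z_i}(s\ell_i)$ with $\rho=\sqrt{R_i}$.
\ProofEnd

Part (a) of Theorem \ref{geom} follows by taking $M_i=M$ and $\ell_i=R_i/10$, and passing to subsequences along which $\gamma(R_i)$ converges.

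\begin{lemma}\label{gap}
There is $C_0=C_0(n)$ such that, if $r(y)=R\ge1$ and $d(y,\gamma(R))\le R$, then $d(y,\gamma(R))\le C_0\sqrt{v(R)}$.
\end{lemma}

\Proof{Lemma}
Otherwise there is a sequence of examples in which $\ell_i=d(y_i,\gamma_i(R_i))/10$ satisfies $\ell_i/\sqrt{v_i(R_i)}\to\infty$. Since $v_i(R_i)\ge cR_i$, also $\ell_i/\sqrt{R_i}\to\infty$.

Pass to a limit $X$ of $(M_i,\ell_i^{-1}d,\gamma_i(R_i))$. The rays converge to a minimizing geodesic $\bar\gamma:[-10,\infty)\to X$ with $\bar\gamma(0)$ the base point. The functions $(r-R_i)/\ell_i$ converge to a function $\bar r$ with $\bar r(\bar\gamma(s))=s$. The points $y_i$ converge to a point $y$ with $d(y,\bar\gamma(0))=10$ and $\bar r(y)=0$.

If $X$ were a line or a half-line, then $y=\bar\gamma(\pm10)$, which is impossible. So $k\ge2$ by (L1). Corollary \ref{limit} then gives $\ell_i=O(\sqrt{v_i(R_i)})$, a contradiction.
\ProofEnd

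\Proof{Theorem \ref{main}}
Suppose that $M$ is not a cylinder. We claim that
\[
\Sigma_R\subset\bar B_{\gamma(R)}\big(2C_0\sqrt{v(R)}\big)\qquad\text{for all }R\ge1 .
\]
This is trivial if $C_0\sqrt{v(R)}\ge R$. Otherwise, $d(\cdot,\gamma(R))$ omits the interval $(C_0\sqrt{v(R)},R]$ on $\Sigma_R$, by Lemma \ref{gap}. As $\Sigma_R$ is connected and contains $\gamma(R)$, the claim follows.

Let $R_0=1$ and $R_{j+1}=R_j+2C_0C_1\sqrt{v(R_j)}$. Lemma \ref{step} gives $\omega(R_j)\ge e^j\omega(1)$. Since $v$ is increasing,
\[
\int_1^Rv^{-1/2}\le2C_0C_1(j+1)\qquad\text{for }R_j\le R<R_{j+1}.
\]
This proves (\ref{growth}).

If $f$ is nonconstant, then $\omega(1)>0$ by unique continuation. If also $v(R)=o(R^2)$, then $\int_1^Rv^{-1/2}/\log R\to\infty$. So $f$ does not have polynomial growth.
\ProofEnd

\Proof{Theorem \ref{geom}(b)}
Choose $R_0\ge1$ so that $C_0\sqrt{v(R)}<R$ for $R\ge R_0$. By Lemma \ref{gap}, the closed condition $d(y,\gamma(r(y)))\le C_0\sqrt{v(r(y))}$ is equivalent on $U_{R_0}$ to the open condition $d(y,\gamma(r(y)))<r(y)$. It holds along $\gamma$, and hence on all of the connected set $U_{R_0}$. This set contains every large sphere.
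\ProofEnd

\section{Proof of Theorem \ref{rate}}

We first prove part (c) of Theorem \ref{geom}. Assume the hypotheses of Theorem \ref{rate}. In this section the meaning of ``large'' may depend on $M$. Put
\[
\bar D(R)=\max\{1,\sup_{s\le R}D(s)\}.
\]
By part (b), $\bar D(R)=O(R^{\alpha/2})$. Since $r-D(r)\le b\le r$, the function $b$ is proper and bounded below.

Let $J(t)$ be the mass that the measure $\Delta b$ gives to $\{b\le t\}$. This is a nondecreasing function. Testing $\Delta b$ against piecewise linear functions of $b$, and using $|\nabla b|=1$, gives
\[
\Vol\{t_1<b<t_2\}=\int_{t_1}^{t_2}J .
\]
So $J$ plays the role of the area of the level sets, whose monotonicity was studied in [So1]. For large $R$ we deduce
\begin{equation}\label{J1}
c\,V(p,R)/R\le J(R)\le C\,V(p,R)/R ,
\end{equation}
\begin{equation}\label{J2}
c\,J(R/2)\le V(\gamma(R),w)/w\le2J(2R)\qquad\text{if }D(R)\le w\le R .
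\end{equation}
Only the first inequality in (\ref{J2}) needs comment. Test $\Delta b$ against the function $\min\{1,(R+w-r)_+/w\}$. It equals $1$ on $\{b\le R/2\}$, and its gradient has length at most $1/w$ and is supported in $\bar B_{\gamma(R)}(2w)$.

The next lemma says that a ball much smaller than the sphere carries only a small part of this area.

\begin{lemma}\label{thin}
For each $\epsilon>0$ there is $\delta=\delta(n,\epsilon)>0$ with the following property. If $D(R)\le\delta R$, $r(y)=R$ and $0<w\le\delta D(R)$, then
\[
\frac{V(y,w)}{w}\le\epsilon\,\frac{V(\gamma(R),D(R))}{D(R)} .
\]
\end{lemma}

\Proof{Lemma}
Take counterexamples with $\delta_i\to0$. Rescale so that $D(R_i)=1$, normalize the measure so that $V(\gamma_i(R_i),1)=1$, and pass to a limit based at $\gamma_i(R_i)$. The rays converge to a line, so the limit is $(\RR\times Z,\,dt\otimes m_Z)$ by (L3).

The limit of $r-R_i$ is injective on this line. It vanishes on the limit of the spheres, which has diameter $1$. So $Z$ is not a point.

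Let $y_i\to(t,z)$. By the second inequality in (\ref{vol}), $V(y_i,s)\ge c\epsilon s$ for each fixed $s>0$ and large $i$. In the limit, $2s\,m_Z(\bar B_z(s))\ge c\epsilon s$ for all $s$. So $z$ is an atom of $m_Z$.

For large $j$, choose $z_j\in Z$ at distance $4^{-j}$ from $z$. The balls $B_{z_j}(4^{-j}/2)$ are disjoint, and by doubling each has measure at least $c\,m_Z(\{z\})$. This is impossible in a bounded set.
\ProofEnd

We now show that the spheres cannot grow much over a range of scales on which $J$ is nearly constant.

\begin{lemma}\label{block}
Let $Q\ge1$. For all large $R$ and all integers $4\le m\le R$,
\[
J(2^{m+2}R)\le\Big(1+\frac Qm\Big)J(R/2)\quad\Longrightarrow\quad\bar D(2^mR)\le C_Q\,\bar D(8R).
\]
\end{lemma}

\Proof{Lemma}
Put $w=\bar D(8R)$, $J_0=J(R/2)$ and $\beta=P_{2w^2}b-b\ge0$. For large $R$ we have $w\le R/4$.

\smallskip\noindent{\em Step 1: $\beta$ is small on average.} Let $\Omega=\{3R/4\le b\le2^{m+1}R\}$. Then
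\[
\int_\Omega\beta=\int_0^{2w^2}\!\!\int P_s1_\Omega\,d(\Delta b)\,ds .
\]
By hypothesis, the region $\{R/2<b\le2^{m+2}R\}$ contributes at most $QJ_0/m$ to the inner integral.

Every other point is at distance at least $\max\{R,b\}/4$ from $\Omega$. There, (\ref{LY}) gives $P_s1_\Omega\le C\exp(-c\max\{R,b\}^2/w^2)$. Now $w=O(R^{\alpha/2})$ with $\alpha<2$, and $J$ grows polynomially. So for large $R$ these points contribute at most $J_0/R\le J_0/m$. Thus
\begin{equation}\label{beta}
\int_\Omega\beta\le C_Q\,w^2J_0/m .
\end{equation}

\noindent{\em Step 2: a good ray.} Let $B=B_{\gamma(R)}(w)$. If $b$ is differentiable at $y$, then the minimal geodesics from $y$ to $\gamma(T)$ converge, as $T\to\infty$, to the ray $\sigma_y(s)=\exp_y(s\nabla b)$. Along it, $b(\sigma_y(s))=b(y)+s$.

Apply Bishop's comparison in polar coordinates about $\gamma(T)$ and let $T\to\infty$. This shows that, for each $s$, the image of $\Vol|_B$ under $y\mapsto\sigma_y(s)$ is at most $\Vol$. The image is carried by $\{|b-R-s|<w\}$, which lies in $\Omega$ for $0\le s\le2^mR$. Hence
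\[
\int_B\int_0^{2^mR}\beta(\sigma_y(s))\,ds\,dy\le2w\int_\Omega\beta .
\]
By (\ref{J2}), $\Vol B\ge cwJ_0$. So by (\ref{beta}), one of these rays, $\sigma$, satisfies
\begin{equation}\label{ray}
\int_0^{2^mR}\beta(\sigma(s))\,ds\le C_Q\,w^2/m .
\end{equation}
Since $P_{2w^2}b$ is $1$-Lipschitz, $\beta(\sigma(s))$ is nonincreasing in $s$.

\smallskip\noindent{\em Step 3: balls along the ray do not collapse.} Fix $R'\in[8R,2^mR]$. By continuity, $r(\sigma(s))=R'$ for some $s\in[2R,2^{m+1}R]$. Write $s=2^qs_0$ with $s_0\in[R,2R]$ and $1\le q\le m$. For $0\le j\le q$ put
\[
s_j=2^js_0,\qquad x_j=\sigma(s_j),\qquad t_j=(1+j/q)w^2 .
\]
Note that $d(x_j,x_{j+1})=s_j$. Since $b$ is $1$-Lipschitz, the distance $W_j=W(P_{t_j}\delta_{x_j},P_{t_{j+1}}\delta_{x_{j+1}})$ satisfies
\[
W_j\ge P_{t_{j+1}}b(x_{j+1})-P_{t_j}b(x_j)\ge s_j-\beta(x_j).
\]
Lemma \ref{twotime} and the inequality $\frac12W_j^2-\frac12s_j^2\ge s_j(W_j-s_j)$ give
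\[
\frac{w^2}q\big(\bar S(x_{j+1},t_{j+1})-\bar S(x_j,t_j)\big)\ \ge\ -s_j\beta(x_j)\ \ge\ -2\int_{s_j/2}^{s_j}\beta(\sigma(s))\,ds .
\]
Sum over $0\le j<q$, and use (\ref{ray}) and (\ref{ent}). We obtain $V(x_q,w)\ge c_QV(x_0,w)$.

We have $R\le r(x_0)\le8R$, so $x_0$ is within distance $w$ of $\gamma(r(x_0))$. Thus $V(x_0,w)\ge cwJ_0$ by (\ref{J2}). Also $J(2R')\le(1+Q)J_0$. Using (\ref{J2}) once more,
\[
\frac{V(x_q,w)}w\ge c_Q\,\frac{V(\gamma(R'),D(R'))}{D(R')} .
\]
Here $r(x_q)=R'$, and $D(R')/R'$ is as small as we like when $R$ is large. So Lemma \ref{thin}, with $\epsilon=c_Q/2$, forces $D(R')\le C_Qw$.
\ProofEnd

\Proof{Theorem \ref{geom}(c)}
Put $a_j=\log J(2^j)$ and $d_j=\log\bar D(2^j)$. By (\ref{J1}), Lemma \ref{block} applies at every large scale with $m=4$ and $Q=Q(n)$. Hence $d_{j+1}\le d_j+C$ for large $j$.

Next, for large $j$,
\begin{equation}\label{dyadic}
j<l\le j+2^j,\quad(l-j)(a_l-a_j)\le1\quad\Longrightarrow\quad d_l\le d_j+C .
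\end{equation}
For $l-j\le6$ this follows from the one-step bound. Otherwise, Lemma \ref{block} with $R=2^{j+1}$, $m=l-j-3$ and $Q=2$ gives $d_{l-2}\le d_{j+4}+C$, and the one-step bound does the rest.

Given a large integer $K$, let $j_0=\lceil\log_2K\rceil$. Let $j_{i+1}$ be the first $l\in(j_i,K]$ with $(l-j_i)(a_l-a_{j_i})>1$, and stop at $j_N$ when there is no such $l$. By (\ref{dyadic}) and the one-step bound, $d_K\le d_{j_0}+C(N+1)$. By the Cauchy--Schwarz inequality,
\[
N\le\sum_{i<N}\sqrt{(j_{i+1}-j_i)(a_{j_{i+1}}-a_{j_i})}\le\sqrt{K(a_K-a_{j_0})}.
\]
Since $\bar D(2^{j_0})\le2^{j_0+1}\le4K$, we conclude that
\[
d_K\le C\sqrt{K(a_K-a_{j_0})}+\log K+C .
\]
By (\ref{J1}), $a_K-a_{j_0}\le(\alpha-1)K\log2+O(1)$, which gives the first assertion. If $\alpha=1$, the monotone sequence $a_j$ converges. Then $a_K-a_{j_0}\to0$, and $d_K=o(\sqrt K)$.
\ProofEnd

\Proof{Theorem \ref{rate}}
Lemma \ref{step} applies at every radius in $[1,R]$ with $\delta=\bar D(R)$. Iterating it gives $\log\omega(R)\ge cR/\bar D(R)-O(1)$. Now insert the bounds of Theorem \ref{geom}(b) and (c).
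\ProofEnd

\section{Examples}

\begin{example}\label{ex1}\rm
Give $\RR^2$ the metric $d\rho^2+A(\rho)^2d\theta^2$, where $A$ is concave, $A=\rho$ near $0$, and $A'=\lambda\in(0,1)$ for large $\rho$. This surface has nonnegative curvature and contains no line. Its volume growth is asymptotic to $\pi\lambda R^2$, with $\lambda$ as small as we like. The function $\exp(\int_1^\rho ds/A(s))\cos\theta$ is harmonic and grows like $\rho^{1/\lambda}$. Products with tori give such examples in every dimension.
\end{example}

\begin{example}\label{ex2}\rm
We use doubly warped products; compare the examples in [So1]. Let $k=n-2\ge2$. Let $a:\RR\to(0,1]$ be smooth and nonincreasing, with bounded derivative and with $a=1$ on $(-\infty,0]$. Define $q\ge0$ and $\eta$ by
\[
q+q^2/k=a(1-a),\qquad\eta=a-q=a^2+q^2/k .
\]
Since $dq/da\le1$, the function $\eta$ is also nonincreasing. On $\RR^2\times S^k$, with $s=\log\rho$, put
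\[
g=d\rho^2+A^2d\theta^2+h^2g_{S^k},\qquad A=\exp\int_0^sa,\qquad h=h_0\exp\Big(-\frac1k\int_0^sq\Big).
\]
For $\rho\le1$ this is a product metric, so $g$ is smooth. With a dot denoting $d/ds$, the eigenvalues of the Ricci tensor are
\[
-\frac{\dot\eta}{\rho^2},\qquad\frac{a-a^2-\dot a+aq}{\rho^2},\qquad\frac{k-1}{h^2}+\frac{\dot q-q+\eta q}{k\rho^2}.
\]
They are nonnegative when $h_0$ is small. The manifold has one end, and its volume density is $Ah^k=h_0^k\exp\int_0^s\eta$. Take $p$ in $\{\rho=0\}$, so that $B_p(R)\subset\{\rho<R\}$.

The function $f=\varphi(\rho)\cos\theta$ is harmonic if $\varphi''+\eta\varphi'/\rho=\varphi/A^2$, with $\varphi=\rho$ on $[0,1]$. Then $z=A\varphi'/\varphi$ satisfies
\[
Az'=1-z^2+(Aq/\rho)z,\qquad z(1)=1 .
\]
As $0\le Aq/\rho\le1$, we get $1\le z\le2$. Since $A/\rho$ is nonincreasing,
\begin{equation}\label{exgrowth}
\log\sup_{B_p(R)}|f|\le2\int_1^R\frac{d\rho}A\le2R\log R\,\exp\Big(-\int_0^{\log R}a\Big).
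\end{equation}

First let $a$ equal a constant $a_\infty\in(0,1)$ for large $s$. The volume growth is then of order $R^\alpha$, where $\alpha=1+\eta(\infty)$, and every $\alpha\in(1,2)$ occurs. By (\ref{exgrowth}),
\[
\limsup_{R\to\infty}\frac{\log\log\omega(R)}{\log R}\le1-a_\infty .
\]
From $q\le\min\{a,1-a\}$ we get
\[
a_\infty\ge\sqrt{\frac{n-2}{n-1}(\alpha-1)}\qquad\text{and}\qquad a_\infty\ge\frac\alpha2-(2-\alpha)^2 .
\]
This proves the claims made about the exponent in Theorem \ref{rate}.

Finally, let $\epsilon(R)$ be any positive function tending to $0$. Choose $s_j\ge1$ tending to infinity with $\epsilon(e^{s_j})\le2^{-j}$ and $\log(2s_j)\le2^{-j}\sqrt{s_j}$. Let $\zeta$ be smooth and nonincreasing, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Choose $a$ so that, for large $s$,
\[
a(s)=3\sum_j2^{-j}s_j^{-1/2}\zeta(s/s_j).
\]
Then $a\in L^2(0,\infty)$ and $\eta\le2a^2$, so the volume growth is linear. On the other hand $\int_0^{s_j}a\ge3\cdot2^{-j}\sqrt{s_j}-O(1)$. So for $R=e^{s_j}$ and large $j$, (\ref{exgrowth}) gives
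\[
\sup_{B_p(R)}|f|\le\exp\big(R\,e^{-\epsilon(R)\sqrt{\log R}}\big).
\]
Thus no fixed rate can replace the $o(\sqrt{\log R})$ in (\ref{linear}).
\end{example}

\end{document}
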